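\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage{enumitem}
\usepackage{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\cC}{\mathcal C}
\newcommand{\cF}{\mathcal F}
\newcommand{\cH}{\mathcal H}
\newcommand{\cL}{\mathcal L}
\newcommand{\cR}{\mathcal R}
\newcommand{\cS}{\mathcal S}
\newcommand{\cT}{\mathcal T}
\newcommand{\sV}{\mathsf V}
\newcommand{\sU}{\mathsf U}
\newcommand{\sS}{\mathsf S}
\newcommand{\sF}{\mathsf F}
\newcommand{\sW}{\mathsf W}
\newcommand{\sJ}{\mathsf J}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\dist}{dist}
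\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\Spin}{Spin}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\title[Curvature energy quantization]{Curvature energy quantization for non-collapsed Einstein manifolds via harmonic spinors}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{53C25, 53C27, 53C29, 35B44}
\keywords{Einstein manifolds; special holonomy; Dirac operator; energy identity.}

\begin{document}

\begin{abstract}
We study the concentration of $|\Rm|^2$ along non-collapsed sequences of Einstein spin$^c$ manifolds of dimension $n\ge5$, without an $L^{n/2}$ curvature bound. At almost every singular point whose tangent cone carries a parallel spinor, the density of the concentrated curvature equals the total energy of a finite tree of four-dimensional Ricci-flat ALE bubbles. This density is an explicit function of the local group. In particular, the curvature energy identity holds for all non-collapsed degenerations of K\"ahler--Einstein metrics and of metrics with holonomy $G_2$ or $\Spin(7)$. The main tool is a version of Witten's positive mass argument, localized along the singular set.
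\end{abstract}

\maketitle

\section{Introduction}

Let $(M,g)$ be a complete connected manifold of dimension $n\ge5$ with $\Ric=\lambda g$, equipped with a spin$^c$ structure. We always assume that the determinant line bundle carries a connection with parallel curvature form $\Omega$. We call $M$ an \emph{Einstein spin$^c$ manifold} and put $\kappa=|\lambda|+|\Omega|$. The main examples are Einstein spin manifolds, where $\Omega=0$, and K\"ahler--Einstein manifolds, where $\Omega$ is the Ricci form. Throughout, $m=n-4$ and $|\Rm|^2=\sum R_{ijkl}^2$.

This article concerns pointed sequences $(M_k,g_k,p_k)$ of such manifolds with
\begin{equation}\label{eq:assume}
 \kappa_k\le K,\qquad \vol B_1(p_k)\ge v>0 .
\end{equation}
A subsequence converges to a space $M_\infty$. By the work of Cheeger--Naber \cite{CN} and Jiang--Naber \cite{JN}, the convergence is smooth away from a closed $m$-rectifiable set $\cS$, and the curvature is locally bounded in $L^2$. Thus, along a further subsequence,
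\begin{equation}\label{eq:defect}
 |\Rm_{g_k}|^2\,dV_{g_k}\rightharpoonup
 |\Rm_{g_\infty}|^2\,dV_{g_\infty}+\vartheta\,\cH^{m}|_{\cS}
\end{equation}
for a locally bounded function $\vartheta$. The energy quantization problem asks whether $\vartheta(x)$ is the sum of the energies of finitely many bubbles at $x$.

In dimension four the answer is classical. The limit is an orbifold, and the lost curvature is carried by finite trees of Ricci-flat ALE spaces \cite{And,BKN,Ti90,Ba,Nak94}. In higher dimensions the same holds for $\int|\Rm|^{n/2}$, provided this integral is bounded. This theory is the basis of the energy identities over degenerating Einstein manifolds obtained by Chen--Zhu for biharmonic maps and Yang--Mills fields \cite{CZ1,CZ2}, and by Chen--Chen--Zhu for Dirac systems \cite{CCZ}. However, an $L^{n/2}$ bound forces the singularities to be isolated. For $n\ge5$ it excludes the product of a torus with a degenerating Kummer surface, as well as Joyce's examples \cite{Joy}.

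For equations on a fixed domain, energy identities above the critical dimension were proved by Lin--Rivi\`ere \cite{LR} for harmonic maps into spheres and by Naber--Valtorta \cite{NV} for stationary Yang--Mills fields, following Lin \cite{Lin} and Tian \cite{Ti00}. There a monotonicity formula shows that the energy in the directions tangent to the concentration set tends to zero. For Einstein metrics, volume monotonicity controls only the Hessians of almost linear functions, which is one derivative short of the curvature. A priori the bubbles could vary along $\cS$ at their own scale, and need not be four-dimensional. For K\"ahler--Einstein and special holonomy metrics, Cheeger--Colding--Tian \cite{CCT} and Cheeger--Tian \cite{CT} studied the structure of $\cS$ and showed that codimension four singularities require a definite amount of energy. To our knowledge the energy identity has remained open in these cases too.

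We prove it by means of the Dirac operator. Let $\Gamma\subset SO(4)$ be a nontrivial finite group acting freely on $S^3$. We call $\R^m\times\R^4/\Gamma$, together with a flat spin$^c$ structure on its regular part, a \emph{spinorial cone} if it has a nonzero parallel spinor. Such a spinor identifies $\R^4$ with $\C^2$ and $\Gamma$ with a subgroup of $U(2)$; see Section~\ref{sec:cones}. Set
\begin{equation}\label{eq:e}
 e(\Gamma)=\frac{384\pi^2}{|\Gamma|}\sum_{\gamma\in\Gamma\setminus\{1\}}\frac1{\det_{\C}(1-\gamma)} .
\end{equation}
If $\Gamma\subset SU(2)$ corresponds to a Dynkin diagram of rank $\ell$, then $e(\Gamma)=32\pi^2(\ell+1-|\Gamma|^{-1})$. Our first result treats the case in which the limit is a cone.

\begin{theorem}\label{thm:cone}
Suppose that the manifolds $M_k$ satisfy \eqref{eq:assume} and converge, with their spinor bundles, to a spinorial cone $\R^m\times\C^2/\Gamma$. Then
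\[
 |\Rm_{g_k}|^2\,dV_{g_k}\rightharpoonup e(\Gamma)\,\cH^m|_{\R^m\times\{0\}} .
\]
\end{theorem}

We return to a general limit. Call $x\in\cS$ \emph{spinorial} if some tangent cone at $x$, with its limit spinor bundle, is a spinorial cone. We denote its group by $\Gamma_x$. A \emph{bubble} at $x$ is a non-flat Ricci-flat ALE four-orbifold $Y$ such that $(M_k,r_k^{-2}g_k,x_k)\to\R^m\times Y$ for some $x_k\to x$ and $r_k\to0$. A \emph{bubble tree} at $x$ consists of a bubble $Y$ with group $\Gamma_x$ at infinity and, for each orbifold point $p\in Y$, a bubble tree of the rescaled sequence at $(0,p)$. The main result is the following.

\begin{theorem}\label{thm:main}
Let $n\ge5$, and let $M_k$ be Einstein spin$^c$ manifolds satisfying \eqref{eq:assume} and \eqref{eq:defect}.
\begin{enumerate}[label=(\arabic*)]
\item At $\cH^m$-almost every spinorial point, $\vartheta(x)=e(\Gamma_x)$.
\item At every spinorial point, a subsequence has a finite bubble tree $Y_1,\dots,Y_J$. The bubbles are K\"ahler, and
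\[
 e(\Gamma_x)=\sum_{j=1}^J\int_{Y_j}|\Rm|^2\,dV
 =32\pi^2\Big(\sum_{j=1}^Jb_2(Y_j)+1-\frac1{|\Gamma_x|}\Big).
\]
\end{enumerate}
\end{theorem}

The manifolds $M_k$ need not have parallel spinors, and $M_\infty$ is not assumed to be an orbifold. The theorem says nothing about non-spinorial points, but in many geometric situations these form a null set.

\begin{corollary}\label{cor:main}
Assume \eqref{eq:assume} and one of the following:
\begin{enumerate}[label=(\alph*)]
\item the $M_k$ are K\"ahler--Einstein;
\item the $M_k$ are spin and have a nonzero parallel or real Killing spinor;
\item the $M_k$ are spin, and the volume density of $M_\infty$ exceeds $1/4$ at $\cH^m$-almost every point of $\cS$.
\end{enumerate}
Then $\cH^m$-almost every point of $\cS$ is spinorial. Hence $\vartheta(x)=e(\Gamma_x)=\sum_j\int_{Y_j}|\Rm|^2$ for $\cH^m$-almost every $x\in\cS$.
\end{corollary}

Case (a) requires no polarization. Case (b) includes $G_2$ and $\Spin(7)$ metrics, nearly K\"ahler six-manifolds, nearly parallel $G_2$-manifolds and simply connected Sasaki--Einstein manifolds. For example, let $(M_k,\varphi_k)$ be closed $G_2$-manifolds with bounded diameter and volume bounded below. The Chern--Weil formula $-16\pi^2\la p_1\cup[\varphi_k],[M_k]\ra=\int|\Rm|^2$ and Corollary~\ref{cor:main} give
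\[
 -\frac12\lim_{k\to\infty}\la p_1\cup[\varphi_k],[M_k]\ra
 =\frac1{32\pi^2}\int_{M_\infty\setminus\cS}|\Rm|^2\,dV
 +\int_\cS\Big(\ell_x+1-\frac1{|\Gamma_x|}\Big)\,d\cH^3 .
\]

The proof measures the distance to the cone by an excess. It is built from the almost linear and almost conical functions of Cheeger--Colding \cite{CC96}, together with almost parallel harmonic spinors. After normalization, the excess may concentrate on the axis of the cone, and we study the resulting defect measures in the spirit of \cite{Lin}. One of them records the size of the bubbles, and another their failure to split off $\R^m$. The key result, Theorem~\ref{thm:balance}, bounds the second by the first. It is a localized form of Witten's argument \cite{Wit}, which was applied to four-dimensional ALE spaces by Nakajima \cite{Nak90} and to four-dimensional bubble trees by Kapovitch--Lott \cite{KL}. We then follow a sequence of extremal curvature density down through the scales until a split bubble appears, and conclude by induction on $|\Gamma|$.

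The paper is organized as follows. Section~\ref{sec:prelim} collects background and elliptic estimates. Section~\ref{sec:charts} introduces the excess and its defect measures. Section~\ref{sec:balance} proves two identities for these measures. In Section~\ref{sec:bubble} we extract a bubble, and in Section~\ref{sec:proofs} we prove the results stated above.

\section{Preliminaries}\label{sec:prelim}

\subsection{Spin$^c$ structures and Dirac operator}
We refer to \cite{LM} for spin geometry. Let $\mathbb S$ be the spinor bundle, $\la\cdot,\cdot\ra$ the real part of its Hermitian product, and $D=e_l\cdot\nabla_l$ the Dirac operator. Here $e_l$ is an orthonormal frame, and repeated indices are summed. Clifford multiplication is skew-adjoint, and $X\cdot X=-|X|^2$. We write $\Delta=-\nabla^*\nabla$.

The Lichnerowicz formula says that $D^2+\Delta$ is a parallel endomorphism of size $O(\kappa)$. The Ricci identity gives $e_l\cdot R^{\mathbb S}(e_l,X)=O(\kappa|X|)$. Hence, if $D\psi=0$ and $X$ is a gradient field,
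\begin{equation}\label{eq:dirac}
\begin{aligned}
 D(X\cdot\psi)&=-(\dv X)\psi-2\nabla_X\psi,\\
 D(\nabla_X\psi)&=\nabla_lX\cdot\nabla_l\psi+O(\kappa|X||\psi|).
\end{aligned}
\end{equation}
Since $\dv\Rm=0$ and $\nabla\Omega=0$, the field $\nabla\psi$ solves a homogeneous equation of the form
\begin{equation}\label{eq:lich}
 \Delta T=\Rm*T+\Omega*T .
\end{equation}
So does the trace-free Hessian of any function with constant Laplacian.

\subsection{Convergence of non-collapsed Einstein manifolds}

\begin{theorem}[\cite{CC97,CoN,CN,JN}]\label{thm:known}
Assume \eqref{eq:assume}. After passing to a subsequence, the following hold.
\begin{enumerate}[label=(\arabic*)]
\item $(M_k,g_k,p_k)$ converges in the pointed Gromov--Hausdorff sense to $(M_\infty,p_\infty)$, and the volume measures converge to $\cH^n$. The convergence is smooth outside a closed set $\cS$ with convex complement.
\item $\cS$ is $m$-rectifiable, and $\cH^m(\cS\cap B_1(p_\infty))+\int_{B_1(p_k)}|\Rm|^2\le C(n,K,v)$.
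\item At $\cH^m$-almost every point of $\cS$ the tangent cone is $\R^m\times\R^4/\Gamma$, with $\Gamma$ acting freely on $S^3$.
\end{enumerate}
\end{theorem}

On compact subsets of the regular part, the curvature of the spinor bundles is bounded with all its derivatives. So these bundles subconverge smoothly, with their connections and Clifford multiplications. The same applies to tangent cones. On a flat tangent cone the limit bundle is flat, because $\kappa$ scales like curvature.

We shall also use the Poincar\'e, Sobolev, mean value and gradient estimates that hold uniformly under \eqref{eq:assume}. From \cite{CC96} we use the segment inequality, the splitting theorem for limit spaces, and the fact that a volume cone is a metric cone.

\subsection{Spinorial cones and ALE spaces}\label{sec:cones}
A flat spin$^c$ structure on the regular part of $\R^m\times\R^4/\Gamma$ is a lift of $\Gamma$ to $\Spin^c(4)$. Its parallel spinors form the space $\mathbb S_m\otimes\mathbb S_4^\Gamma$. If this space is nonzero, orient $\R^4$ so that a positive spinor is invariant. The stabilizer of this spinor in $\Spin^c(4)$ projects isomorphically onto a subgroup $U(2)\subset SO(4)$. Thus $\Gamma\subset U(2)$ and $\mathbb S_4=\Lambda^{0,*}\C^2$.

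As $\Gamma$ acts freely on $S^3$, it fixes no nonzero negative spinor. If it fixes two independent positive spinors, then $\Gamma\subset SU(2)$ and $\det_\C(1-\gamma)=2-\frac12\tr_\R\gamma$. So $e(\Gamma)$ does not depend on the chosen spinor. In the same way, a nonzero parallel positive spinor on a spin$^c$ four-manifold defines a K\"ahler structure.

\begin{lemma}\label{lem:ALE}
Let $Y$ be a Ricci-flat K\"ahler ALE four-orbifold with isolated singularities $\C^2/\Gamma_p$ and group $\Gamma$ at infinity. Then
\[
 \int_Y|\Rm|^2=e(\Gamma)-\sum_pe(\Gamma_p)
 =32\pi^2\Big(b_2(Y)+1-\frac1{|\Gamma|}-\sum_p\Big(1-\frac1{|\Gamma_p|}\Big)\Big).
\]
\end{lemma}

\begin{proof}
The real cohomology of $Y$ in degrees $1,2,3$ is represented by $L^2$ harmonic forms. Since $\Ric=0$ and $W^+=0$, the Bochner formula gives $b_1=b_3=b_2^+=0$. So the Euler number is $1+b_2$ and the signature is $-b_2$. The Gauss--Bonnet and signature formulas \cite{APS,Kaw,Nak90} read
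\begin{align*}
 1+b_2&=\frac1{32\pi^2}\int_Y|\Rm|^2+\frac1{|\Gamma|}+\sum_p\Big(1-\frac1{|\Gamma_p|}\Big),\\
 -b_2&=-\frac1{48\pi^2}\int_Y|\Rm|^2-\eta(\Gamma)+\sum_p\eta(\Gamma_p),
\end{align*}
where $\eta(\Gamma)=|\Gamma|^{-1}\sum_{\gamma\ne1}\det(1+\gamma)/\det(1-\gamma)$. We have
\[
 \frac{\det(1+\gamma)}{\det(1-\gamma)}+1=\frac2{\det(1-\gamma)}+\frac2{\det(1-\gamma^{-1})},
\]
and hence $\eta(\Gamma)+1-|\Gamma|^{-1}=e(\Gamma)/96\pi^2$. Adding the two formulas completes the proof.
\end{proof}

Applied to Kronheimer's manifolds \cite{Kro}, the lemma gives the value of $e(\Gamma)$ for $\Gamma\subset SU(2)$ stated after \eqref{eq:e}.

\subsection{Elliptic estimates near a flat cone}
On $\R^m\times\R^4/\Gamma$, let $y\in\R^m$ be the first coordinate and $r$ the distance to the \emph{axis} $\R^m\times\{0\}$.

\begin{lemma}\label{lem:approx}
Suppose that $\kappa_k\to0$ and that $B_T(q_k)\subset M_k$ converges to a ball in a spinorial cone. Let $T'<T$.
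\begin{enumerate}[label=(\arabic*)]
\item Let $w_k$ and $\psi_k$ be uniformly bounded on $B_T(q_k)$, with $\Delta w_k=c$ constant and $D\psi_k=0$. Then on $B_{T'}$ no limit of the measures $(|\nabla^2w_k|^2+|\nabla\psi_k|^2)\,dV$ charges the axis.
\item Every $\Gamma$-invariant polynomial $w$ with $\Delta w=c$ constant is a uniform limit of solutions of $\Delta w_k=c$ on $B_{T'}(q_k)$. Every parallel spinor is a limit of uniformly bounded harmonic spinors on $B_{T'}(q_k)$. In both cases the convergence is smooth off the axis.
\end{enumerate}
\end{lemma}

\begin{proof}
(1) The Bochner and Lichnerowicz formulas give
\[
 \int\zeta^2(|\nabla^2w_k|^2+|\nabla\psi_k|^2)
 \le C\int(|\nabla\zeta|^2+\kappa_k\zeta^2)(|\nabla w_k|^2+|\psi_k|^2).
\]
Let $\zeta$ be a cutoff for the $t$-neighbourhood of a compact piece of the axis. By the gradient estimate and volume convergence, the right side is at most $Ct^2+o(1)$.

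(2) Fix $T''\in(T',T)$ and work on $B_{T''}(q_k)$. Multiply $w$ and the parallel spinor by a cutoff that vanishes for $r\le t_k$ and equals $1$ for $r\ge2t_k$, where $t_k\to0$ slowly. Its gradient tends to zero in $L^2$. Transplanting to $M_k$, we get $\tilde w_k$ and $\tilde\psi_k$ with $\Delta\tilde w_k-c\to0$ in $W^{-1,2}$ and $D\tilde\psi_k\to0$ in $L^2$.

The operators $-\Delta$ and $D^2$ are uniformly coercive on $W^{1,2}_0$. Solve $\Delta\xi_k=\Delta\tilde w_k-c$ and $D^2\chi_k=D\tilde\psi_k$ in $W_0^{1,2}$. Then $\xi_k\to0$ and $D\chi_k\to0$ in $L^2$. Take $w_k=\tilde w_k-\xi_k$ and $\psi_k=\tilde\psi_k-D\chi_k$, and apply the interior estimates.
\end{proof}

\section{Blow-up analysis near a spinorial cone}\label{sec:charts}

Fix a spinorial cone $\cC$ with group $\Gamma$. Let $d$ be the complex dimension of its space of parallel spinors, and put $R=100n$. Unless otherwise indicated, constants $C$ depend only on $n$ and $\Gamma$. We denote the volume of the unit ball in $\R^j$ by $\omega_j$. The indices $i,j$ on tensors range from $1$ to $m$. We pass to subsequences without comment and often omit the index $k$.

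\subsection{Charts and their excess}
Consider data $\cF=(M,g,q,u,f,\psi)$ of the following kind. The manifold $M$ is Einstein spin$^c$, with $\vol B_1(q)\ge\omega_n/(2|\Gamma|)$ and $|\Rm|\le1$ on $B_{1/2}(q)$. On $B_R(q)$ we are given $u=(u_1,\dots,u_m)$, $f$ and $\psi=(\psi^1,\dots,\psi^d)$ with
\[
 \Delta u_i=0,\qquad\Delta f=n,\qquad D\psi=0 .
\]
They are normalized at $q$ as follows: $u=0$, $f=\frac12$, the vectors $\nabla u_1,\dots,\nabla u_m,\nabla f$ are orthonormal, and the spinors $\sqrt d\,\psi^\alpha$ are orthonormal for the Hermitian product. We view $\psi$ as a section of $\mathbb S\otimes\C^d$, so $|\psi(q)|=1$. Put
\begin{gather*}
 \rho=f-\tfrac12|u|^2,\qquad X=\nabla\rho,\qquad X_i=\nabla u_i,\\
 H_i=\nabla^2u_i,\qquad H=\nabla^2f-g-u_iH_i,\qquad G=\textstyle\sum_i|H_i|^2+|\nabla\psi|^2,\\
 a_{ij}=\la X_i,X_j\ra-\delta_{ij},\qquad b_i=\la X,X_i\ra,\qquad P=|X|^2-2\rho .
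\end{gather*}
The tensors $H,H_i$ are trace-free, and $a,b,P$ vanish at $q$. Differentiation gives
\begin{equation}\label{eq:first}
\begin{gathered}
 \nabla_ZX=Z-\la Z,X_i\ra X_i+HZ,\qquad\dv X=4-\tr a,\\
 \nabla a_{ij}=H_iX_j+H_jX_i,\qquad\nabla b_j=HX_j+H_jX-a_{ij}X_i,\\
 \nabla P=2HX-2b_iX_i .
\end{gathered}
\end{equation}
The \emph{tangential excess} and the \emph{excess} of $\cF$ are
\[
 F=\int_{B_R(q)}G\,dV+\sqrt\kappa,\qquad E=F+\int_{B_R(q)}|H|^2\,dV .
\]
Note that $\kappa\le E^2$.

\begin{lemma}\label{lem:compact}
If $E\le1$, then $u,\nabla u,f,\nabla f,\psi$ are bounded by $C$ on $B_{R-2}(q)$. If $E_k\to0$, then $B_{10n}(q_k)$ subconverges to a ball in a flat cone $\R^m\times\R^4/\Gamma'$, where $\Gamma'$ acts freely on $S^3$ and $|\Gamma'|\le C$. Moreover $\psi$ converges to a parallel section, and $u\to y$, $\rho\to r^2/2$ and $\max(P,0)\to0$ uniformly.
\end{lemma}

\begin{proof}
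The geometry near $q$ is bounded, so \eqref{eq:lich} and the normalization give the bounds near $q$. The Poincar\'e and mean value inequalities extend them, first for $|\nabla u|$ and $|\psi|$ and then for $|\nabla f|$.

Let $E_k\to0$. On the regular part of the limit ball we have $\nabla^2u=0$, $\nabla^2f=g$ and $\nabla\psi=0$. By the normalization,
\[
 |\nabla f|^2=2f,\qquad\la\nabla f,\nabla u_i\ra=u_i,\qquad\la\nabla u_i,\nabla u_j\ra=\delta_{ij}.
\]
In particular $\sqrt{2f}$ is $1$-Lipschitz. By the segment inequality, any two points of $B_{R/3}(q)$ are joined by a minimizing geodesic along which $f''=1$. Hence $f\ge\frac12(\dist(q,\cdot)-1)^2$, and $f$ attains its minimum $f_0$ at some $o\in\overline B_2(q)$. Testing $\Delta f=n$ with $(f_0+t-f)_+$ gives $2f_0\le nt$ for all small $t>0$. So $f_0=0$, and the geodesics from $o$ show that $f=\frac12\dist(o,\cdot)^2$.

Now $\Delta f=n$ implies that $t^{-n}\vol B_t(o)$ is constant for $t\le R/4$. Thus $B_{R/8}(o)$ is a ball in a metric cone. The $u_i$ are harmonic and homogeneous of degree one, with orthonormal gradients, so this cone splits off $\R^m$. By Theorem~\ref{thm:known} the link of the other factor is a smooth Einstein three-manifold, hence a space form. The volume bound controls $|\Gamma'|$.

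Finally, let $f^z=f-z\cdot u+\frac12|z|^2$ and $P^z=|\nabla f^z|^2-2f^z$ for $z\in\R^m$. Then $\Delta P^z\ge-C\kappa$ and $P^z\to0$ in $L^1$, uniformly for bounded $z$. The mean value inequality gives $\max(P^z,0)\to0$ uniformly. It remains to note that $P(x)=P^{u(x)}(x)$.
\end{proof}

Up to isomorphism there are finitely many such cones with flat spinor bundle, and they are isolated from each other. So, for a small $\eps_0$, each $\cF$ with $E\le\eps_0$ is close to exactly one of them. We call $\cF$ a \emph{chart} if $E\le\eps_0$ and this cone is $\cC$. A chart has $E>0$, since $M$ is smooth and $\cC$ is not. A sequence of charts with $E_k\to0$ is called \emph{degenerating}. It converges to $\cC$ on $B_{10n}$.

\begin{lemma}\label{lem:pointwise}
Let $t>0$. If $E$ is small enough in terms of $t$, then on $\{\rho\ge t\}\cap B_{9n}(q)$,
\[
 |H|+G^{1/2}+|a|+|b|+|P|+|\Rm|\le C_tE^{1/2}.
\]
\end{lemma}

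\begin{proof}
By \eqref{eq:lich}, the fields $H_i$, $\nabla^2f-g$ and $\nabla\psi$ are $O(E^{1/2})$ in $C^1$ on compact sets off the axis. Integrating \eqref{eq:first} from $q$ bounds $a,b,P$. The Ricci identity bounds $\Rm(\cdot,\cdot)\nabla u_i$ and $\Rm(\cdot,\cdot)\nabla f$. These $m+1$ gradients are uniformly independent and have a three-dimensional orthogonal complement. The remaining components of $\Rm$ are therefore determined by the Ricci tensor, up to an error $O(E^{1/2})$.
\end{proof}

\subsection{Subcharts and curvature density}
Let $Q=(-1,1)^m$, $z\in Q$ and $0<s\le1/(10R)$. Let $w$ be harmonic on $B_{5n}(q)$ with $|w|\le K_0E^{1/2}$. The constant $K_0=K_0(n,\Gamma)$ is fixed in Lemma~\ref{lem:decay}, and elsewhere we take $w=0$. If $E$ is small in terms of $s$, choose $q'$ with $u(q')=z$ and $\rho(q')=s^2/2$. Define
\begin{gather*}
 g'=(s')^{-2}g,\qquad u'=(s')^{-1}A(u-z),\qquad\psi'=A'\psi,\\
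 f'=(s')^{-2}\big(\rho+\tfrac12|u-z|^2-w-\beta\cdot(u-z)-\beta_0\big).
\end{gather*}
By Lemma~\ref{lem:pointwise}, the constants can be chosen so that the normalization holds at $q'$ and
\[
 |s'-s|+|A-I|+|A'-I|+|\beta|+|\beta_0|\le C_sE^{1/2}.
\]
We call the result $\cF'$ a \emph{subchart at $(z,s)$}. Its domain $B'=B_{Rs'}(q')$ lies in $B_{5n}(q)\cap\{|u-z|<2Rs\}$. As endomorphisms,
\begin{equation}\label{eq:Hchild}
 H'=H-\nabla^2w+O_s(E^{1/2})\textstyle\sum_i|H_i| .
\end{equation}
Hence, for fixed $s$ and as $E\to0$,
\begin{equation}\label{eq:child}
\begin{aligned}
 F'&=(1+o(1))\Big(s^{2-n}\int_{B'}G\,dV_g+s\sqrt\kappa\Big),\\
 E'&=F'+s^{-n}\int_{B'}|H-\nabla^2w|^2\,dV_g+o(E).
\end{aligned}
\end{equation}
In particular, $E'\le Cs^{-n}E$ and $\cF'$ is a chart when $E$ is small.

Let $\phi(y)=\prod_i(1-|y_i|)_+$. Fix a smooth $\chi:\R\to[0,1]$ that equals $1$ on $(-\infty,\frac14]$ and $0$ on $[\frac12,\infty)$. The \emph{curvature density} of a chart is
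\[
 \Theta(\cF)=\int_{B_{5n}(q)}\phi(u)\chi(\rho)|\Rm|^2\,dV .
\]
Theorem~\ref{thm:known} gives $0\le\Theta\le C$. For an integer $L\ge10R$ and $z\in Q_L:=Q\cap L^{-1}\Z^m$, put $p_z=L^{-m}\phi(z)$. Then
\begin{equation}\label{eq:hat}
 \phi(y)=\sum_{z\in Q_L}p_zL^m\phi(L(y-z)),\qquad\sum_{z\in Q_L}p_z=1 .
\end{equation}

\begin{lemma}\label{lem:mean}
Let $\cF_z$ be subcharts at $(z,1/L)$ for $z\in Q_L$. If $E$ is small in terms of $L$, then
\[
 \Big|\Theta(\cF)-\sum p_z\Theta(\cF_z)\Big|\le C_LE^{1/2},\qquad
 \sum p_zF(\cF_z)\le C_1L^2F,
\]
where $C_1$ does not depend on $L$.
\end{lemma}

\begin{proof}
In $\cF_z$ we have $|u'-L(u-z)|+|\rho'-L^2\rho|\le C_LE^{1/2}$. The $L^2$ curvature bound then gives
\[
 \Theta(\cF_z)=L^m\int\phi(L(u-z))\chi(L^2\rho)|\Rm|^2\,dV_g+O_L(E^{1/2}).
\]
Sum these with \eqref{eq:hat}, and use Lemma~\ref{lem:pointwise} on the set where $\chi(L^2\rho)\ne\chi(\rho)$. This proves the first inequality. The second follows from \eqref{eq:child}, since $p_z\le L^{-m}$ and the domains $B'$ have bounded overlap.
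\end{proof}

\subsection{Defect measures of the excess}
Consider a degenerating sequence. After division by $E^{1/2}$, the fields $H_i$, $\nabla^2f-g$ and $\nabla\psi$ converge smoothly off the axis. On the cover $\R^m\times(\R^4\setminus\{0\})$, the limits have harmonic components in $L^2$. These extend harmonically across the axis, because a cutoff at distance $t$ has Laplacian $O(t^{-2})$ on a set of volume $O(t^4)$. Hence the limits $\bar H,\bar H_i,\bar\Psi$ of $E^{-1/2}(H,H_i,\nabla\psi)$ are smooth on the cover, and
\begin{equation}\label{eq:smooth}
 |\bar H|+|\nabla\bar H|+|\bar H_i|+|\bar\Psi|\le C\quad\text{on }B_{5n}.
\end{equation}
We call the sequence \emph{concentrated} if all these limits vanish.

Let $\mathbf B=\{|y|<n\}$, viewed as part of the axis. Let $\sV,\sU,\sS$ be the restrictions to $\mathbf B$ of the weak limits of
\[
 E^{-1}|H|^2\,dV,\qquad E^{-1}\textstyle\sum_i|H_i|^2\,dV,\qquad E^{-1}|\nabla\psi|^2\,dV,
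\]
respectively, and put $\sF=\sU+\sS$.

Let $\alpha=1/(2n)$. We call a chart \emph{decaying} if it has subcharts $\cF_z$ at $(z,1/L)$, $z\in Q_L$, with $\sum p_zE(\cF_z)^\alpha\le\frac12E^\alpha$.

\begin{lemma}\label{lem:decay}
Let $L\ge L_0(n,\Gamma)$. If a degenerating sequence has $(\sV+\sF)(Q)=0$, then $\cF_k$ is decaying for large $k$.
\end{lemma}

\begin{proof}
The value $\bar H(z)$ at the axis point $z$ is trace-free and $\Gamma$-invariant. So it is the Hessian of an invariant harmonic quadratic form on $\R^n$. Approximate this form by harmonic functions $w_k$ as in Lemma~\ref{lem:approx}, and take $w=E_k^{1/2}w_k$. By \eqref{eq:smooth} this is admissible for a suitable $K_0$ independent of $L$.

If $\dist(z,\partial Q)>2R/L$, no concentration occurs on $B'$, by the hypothesis and Lemma~\ref{lem:approx}(1). Then \eqref{eq:child} and \eqref{eq:smooth} give $\limsup E(\cF_z)/E\le C/L$. The other points $z$ have total weight at most $C/L$ and satisfy $E(\cF_z)\le CL^nE$. Therefore
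\[
 \limsup E^{-\alpha}\sum p_zE(\cF_z)^\alpha\le CL^{-\alpha}+CL^{-1/2},
\]
which is less than $\frac12$ for large $L$.
\end{proof}

We now fix an integer $L\ge\max(L_0,2C_1,10R)$. We also fix $\eps_1\in(0,\eps_0)$ so small that, for $E\le\eps_1$, the subcharts of scale $1/L$ are charts with $Ls'\in[\frac12,2]$, Lemma~\ref{lem:mean} holds, and Lemma~\ref{lem:pointwise} holds with $t=\frac14$.

\section{Two identities on the singular axis}\label{sec:balance}

This section proves the following theorem.

\begin{theorem}\label{thm:balance}
For a concentrated sequence there are $\R^m$-valued measures $\sW,\sJ$ on $\mathbf B$ such that, as distributions,
\begin{equation}\label{eq:balance}
 \nabla\sV=-4\sW,\qquad\sU+4\sS=\dv\sJ,
\end{equation}
and such that for all $\xi,\eta\in C_c(\mathbf B)$,
\begin{equation}\label{eq:CS}
 \int|\xi\eta|\,d(|\sW|+|\sJ|)\le C\|\xi\|_{L^2(\sV)}\|\eta\|_{L^2(\sF)} .
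\end{equation}
Consequently:
\begin{enumerate}[label=(\alph*)]
\item $\sV$ is absolutely continuous, and it is a constant multiple of $dy$ if $\sF=0$;
\item $\int\eta^2\,d\sF\le C\int|\nabla\eta|^2\,d\sV$ for all $\eta\in C_c^\infty(\mathbf B)$.
\end{enumerate}
\end{theorem}

We fix a concentrated sequence for the whole section.

\subsection{Small quantities}
Call a sequence of fields \emph{moderate} if its norm in $L^2(B_{5n})$ is $O(E^{1/2})$, and \emph{small} if this norm is $o(E^{1/2})$. The fields $H,H_i,\nabla\psi$ are moderate. The product of a small and a moderate field is $o(E)$ in $L^1$.

At $q$, project $X_j\cdot\psi^\alpha$ orthogonally onto the complex span of $\psi^1,\dots,\psi^d$. This defines bounded constant skew-Hermitian matrices $c_j$. They act on the factor $\C^d$ of $\mathbb S\otimes\C^d$ and commute with Clifford multiplication. Put
\[
 \epsilon_j=X_j\cdot\psi-c_j\psi,\qquad h=\tfrac12(|\psi|^2-1).
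\]

\begin{lemma}\label{lem:small}
The fields $a$, $b$, $P$, $h$, $\epsilon_j$ and $|X||\nabla\psi|$ are small.
\end{lemma}

\begin{proof}
On compact sets off the axis, $H,H_i,\nabla\psi$ are $o(E^{1/2})$. The same holds for $\nabla\epsilon_j$ and, by integration from $q$, for $a,b,P,h$.

Suppose that $|\epsilon_j(q)|\ge cE^{1/2}$ along a subsequence. Then $\epsilon_j/|\epsilon_j(q)|$ converges to a nonzero $d$-tuple of parallel spinors, each orthogonal to the limits of all the $\psi^\alpha$. This is impossible, since those limits span the parallel spinors of $\cC$. So $\epsilon_j$ is also $o(E^{1/2})$ on compact sets off the axis.

Now treat $a,b,P,h,\epsilon_j$ in this order. By \eqref{eq:first} and the definitions, each has moderate gradient. The Poincar\'e and Sobolev inequalities show that each is $O(E^{1/2})$ in $L^{2n/(n-2)}$. As thin neighbourhoods of the axis have small volume, each is small. The last assertion follows from $|X|^2=2\rho+P\le r^2+o(1)$.
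\end{proof}

\subsection{Residues}
The functions $a,b,P,h$ have poles of order $E/r^2$ along the axis, but their smooth parts may be much larger than $E$. We isolate the poles by a suitable class of test functions.

A test function is an element $\varphi(y,\rho)$ of $C_c^\infty(\mathbf B\times(-1,1))$. A sequence of functions $v$ on $M_k$ defines the sequence of distributions
\[
 [v](\varphi)=E^{-1}\int_{B_{5n}(q)}v\,\varphi(u,\rho)\,dV .
\]
We write $T\simeq T'$ if $T-T'\to0$ as distributions, and $v\simeq v'$ if $[v]\simeq[v']$. Put
\[
 \cL_\perp=2\rho\partial_\rho^2+4\partial_\rho,\qquad\cL=\Delta_y+\cL_\perp,\qquad
 (\cR T)(\varphi)=-T\big((2\rho\partial_\rho+4)\varphi\big).
\]
On the cone, $\cL$ is the Laplacian and $\cR$ is $r\partial_r$. We write $\partial_j=\partial/\partial y_j$ and $\varphi_j=\partial_j\varphi$. If $v$ is moderate, then
\begin{equation}\label{eq:parts}
 [X_jv]\simeq\partial_j[v],\qquad[Xv]\simeq\cR[v],\qquad[\Delta v](\varphi)=[v](\cL\varphi)+o(1).
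\end{equation}
Indeed, after integration by parts each error term is a bounded multiple of $v$ times $a$, $b$ or $P$.

Let $\cT_N$ be the space of all $\cL^N(\rho^N\varphi)$, where $\varphi$ is a test function. We say that a sequence $T$ has \emph{residue} $\nu\in\mathcal D'(\mathbf B)$ if, for all large $N$,
\[
 T(\cL\theta)\to\nu(\theta|_{\rho=0})\qquad\text{for every }\theta\in\cT_N .
\]
Since $\cL_\perp\rho^N=2N(N+1)\rho^{N-1}$, the restriction of $\cL^N(\rho^N\varphi)$ to $\rho=0$ is a positive multiple of $\varphi|_{\rho=0}$. So the residue is unique. It is linear in $T$ and invariant under $\simeq$. We write $\Res v$ for the residue of $[v]$.

\begin{lemma}\label{lem:res}
We have $\cT_{N+1}\subset\cT_N$, $\partial_j\cT_N\subset\cT_N$ and $\rho\partial_\rho\cT_{N+1}\subset\cT_N$. Moreover:
\begin{enumerate}[label=(\roman*)]
\item If $T$ has a residue, then $T(\theta)\to0$ for all $\theta\in\cT_N$ when $N$ is large.
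\item If $T$ has residue $\nu$, then $\partial_jT$ and $\cR T$ have residues $\partial_j\nu$ and $-2\nu$.
\item Let $v$ be moderate with $\Delta v\simeq v_1+v_2$. If $E^{-1}v_1\,dV$ converges to a measure $\nu$ on the axis and $v_2$ has a residue, then $\Res v=\nu$.
\end{enumerate}
\end{lemma}

\begin{proof}
The functions $\cL(\rho^{N+1}\varphi)$ and $\cL_\perp(\rho^{N+1}\varphi)$ are divisible by $\rho^N$. The commutator of $\cL$ with $\rho\partial_\rho$ is $\cL_\perp$, so
\[
 \rho\partial_\rho\cL^{N+1}=\cL^{N+1}\rho\partial_\rho-(N+1)\cL^N\cL_\perp .
\]
The inclusions follow. Each $\theta\in\cT_{N+1}$ equals $\cL\theta'$ with $\theta'=\cL^N(\rho^{N+1}\varphi)\in\cT_N$ and $\theta'|_{\rho=0}=0$. This proves (i). The statement on $\partial_jT$ is immediate. The statement on $\cR T$ follows from (i) and
\[
 (2\rho\partial_\rho+4)\cL\theta=\cL(2\rho\partial_\rho+2)\theta+2\Delta_y\theta .
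\]
Finally, (iii) follows from (i) and \eqref{eq:parts}.
\end{proof}

\subsection{The first identity}
Let $\sW_j$ be the limit of $E^{-1}\la H,H_j\ra\,dV$. It is carried by the axis, because the sequence is concentrated. Put $Z_j=H_j(X,X)$. From \eqref{eq:first} we obtain
\begin{equation}\label{eq:components}
\begin{aligned}
 H_j(X_i,X_i)&=X_ia_{ij}-\tfrac12X_j\tr a,\\
 2H_j(X,X_i)&=Xa_{ij}+X_ib_j-X_jb_i,\\
 H(X_i,X_i)&=X_ib_i+\tr a+|a|^2-\tfrac12X\tr a,\\
 Z_j&=Xb_j-b_j-\tfrac12X_jP .
\end{aligned}
\end{equation}
We also have $\Delta X_i=\lambda X_i$, $\Delta X=\lambda X-\nabla\tr a$ and
\[
 |\nabla X|^2=4+|a|^2-2H(X_i,X_i)+|H|^2 .
\]
Together with the Lichnerowicz formula, these give
\begin{align*}
 \Delta a_{ij}&\simeq2\la H_i,H_j\ra,&
 \Delta b_j&\simeq2\la H,H_j\ra-2X_ia_{ij},\\
 \Delta h&\simeq|\nabla\psi|^2,&
 \Delta P&\simeq2|H|^2-4X_ib_i-2\tr a .
\end{align*}
By Lemma~\ref{lem:res}, each $a_{ij}$ has a residue, and
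\begin{equation}\label{eq:residues}
 \Res\tr a=2\sU,\qquad\Res b_j=2\sW_j,\qquad\Res P=2\sV,\qquad\Res h=\sS .
\end{equation}
So all the quantities in \eqref{eq:components} have residues, and
\begin{equation}\label{eq:Z1}
 \Res Z_j=-6\sW_j-\partial_j\sV .
\end{equation}

We compute this residue a second time. Integrating
\[
 \dv(H_jX)=\la H,H_j\ra-H_j(X_i,X_i)+\lambda b_j
\]
against $\varphi(u,\rho)$ gives
\[
 -[Z_j](\partial_\rho\varphi)-[H_j(X,X_i)](\varphi_i)
 =[\la H,H_j\ra](\varphi)-[H_j(X_i,X_i)](\varphi)+o(1).
\]
Take $\varphi=(2\rho\partial_\rho+2)\theta$ with $\theta\in\cT_N$ and $N$ large. Then $\varphi\in\cT_{N-1}$, $\partial_\rho\varphi=\cL\theta-\Delta_y\theta$, and $\varphi=2\theta$ at $\rho=0$. Lemma~\ref{lem:res}(i) yields
\begin{equation}\label{eq:Z2}
 \Res Z_j=-2\sW_j .
\end{equation}
Comparing \eqref{eq:Z1} and \eqref{eq:Z2}, we get $\nabla\sV=-4\sW$.

\subsection{The second identity}
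For a vector field $Z$, put $\varpi_j(Z)=\la X\cdot\nabla_Z\psi,X_j\cdot\psi\ra$. The Clifford relations give
\begin{equation}\label{eq:cliff}
 \la\nabla_Z\psi,X_j\cdot X\cdot\psi\ra=\varpi_j(Z)-2b_j\,Zh .
\end{equation}
By \eqref{eq:first} and $D\psi=0$,
\begin{equation}\label{eq:contract}
 \nabla_lX\cdot\nabla_l\psi=-X_j\cdot\nabla_{X_j}\psi+He_l\cdot\nabla_l\psi .
\end{equation}
Since $D$ is symmetric,
\[
 \int\la D\nabla_X\psi,\varphi X\cdot\psi\ra=\int\la\nabla_X\psi,D(\varphi X\cdot\psi)\ra .
\]
By \eqref{eq:dirac}, \eqref{eq:cliff}, \eqref{eq:contract} and Lemma~\ref{lem:small}, the left side is $\int\varphi\,\varpi_j(X_j)+o(E)$. The integrand on the right side equals
\[
 -\big((2\rho+P)\partial_\rho\varphi+(4-\tr a)\varphi\big)Xh
 +\varphi_j\big(\varpi_j(X)-2b_jXh\big)-2\varphi|\nabla_X\psi|^2 .
\]
Hence
\begin{equation}\label{eq:witten}
 [\varpi_j(X_j)]\simeq\cR^2[h]-\partial_j[\varpi_j(X)] .
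\end{equation}

To express $\varpi_j$ by derivatives of small functions, put
\[
 t_j=\la X\cdot\psi,c_j\psi\ra,\qquad
 t_{ij}=\la X_i\cdot\psi,c_j\psi\ra-\delta_{ij},\qquad\tau_j=t_j-b_j .
\]
For any vector field $Z$ we have
\[
 \la Z\cdot\psi,c_j\psi\ra=(1+2h)\la Z,X_j\ra-\la Z\cdot\psi,\epsilon_j\ra .
\]
So $t_j,t_{ij},\tau_j$ are small, and $\la Z\cdot\psi,c_j\psi\ra\simeq\la Z,X_j\ra$ whenever $Z$ is moderate. The operators $c_j$ and $X\cdot$ are skew and commute, so
\[
 Zt_j=\la\nabla_ZX\cdot\psi,c_j\psi\ra+2\la X\cdot\nabla_Z\psi,c_j\psi\ra .
\]
Also $Zb_j=\la\nabla_ZX,X_j\ra+H_j(Z,X)$. We apply these formulas with $Z=X_j$ and with $Z=X$. The fields $\nabla_{X_j}X$ and $\nabla_XX-X$ are moderate by \eqref{eq:first}. We obtain
\[
 2\varpi_j(X_j)\simeq X_j\tau_j+\tfrac12X\tr a,\qquad
 2\varpi_j(X)\simeq X\tau_j-\tau_j+Z_j .
\]
Substituting in \eqref{eq:witten} gives
\begin{equation}\label{eq:witten2}
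 2\cR^2[h]\simeq\tfrac12\cR[\tr a]+\partial_j\cR[\tau_j]+\partial_j[Z_j] .
\end{equation}

\begin{proof}[Proof of Theorem~\ref{thm:balance}]
It remains to find the residue of $t_j$. For $Z=X$ or $Z=X_i$,
\begin{align*}
 \Delta\la Z\cdot\psi,c_j\psi\ra
 &=\la\Delta Z\cdot\psi,c_j\psi\ra+4\la\nabla_lZ\cdot\nabla_l\psi,c_j\psi\ra\\
 &\quad+2\la Z\cdot\nabla_l\psi,c_j\nabla_l\psi\ra+O(\kappa).
\end{align*}
With $Z=X_i$ we get $|\Delta t_{ij}|\le C(G+\kappa)$, so $t_{ij}$ has a residue. With $Z=X$ we use \eqref{eq:contract}, the formula $\Delta X=\lambda X-2H_iX_i$, and
\[
 X_it_{ij}=\la H_iX_i\cdot\psi,c_j\psi\ra+2\la X_i\cdot\nabla_{X_i}\psi,c_j\psi\ra .
\]
The result is
\[
 \Delta t_j\simeq4\la He_l\cdot\nabla_l\psi,c_j\psi\ra-2X_it_{ij}.
\]
Thus $\Res t_j=\mathsf T_j$, where $\mathsf T_j$ is the limit of $4E^{-1}\la He_l\cdot\nabla_l\psi,c_j\psi\ra\,dV$. Taking residues in \eqref{eq:witten2}, with \eqref{eq:residues} and \eqref{eq:Z2}, we find
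\[
 8\sS=-2\sU-2\partial_j(\mathsf T_j-2\sW_j)-2\partial_j\sW_j .
\]
This is the second identity in \eqref{eq:balance}, with $\sJ=\sW-\mathsf T$.

The densities defining $\sW$ and $\mathsf T$ are bounded by $CE^{-1}|H|G^{1/2}$. So \eqref{eq:CS} follows from the Cauchy--Schwarz inequality. A distribution whose gradient is a measure is a locally integrable function, and $\sW=0$ if $\sF=0$. This proves (a). Finally,
\[
 \int\eta^2\,d\sF\le-2\int\eta\nabla\eta\cdot d\sJ\le C\|\nabla\eta\|_{L^2(\sV)}\|\eta\|_{L^2(\sF)},
\]
which proves (b).
\end{proof}

\section{Neck analysis and extraction of a bubble}\label{sec:bubble}

Assume that degenerating sequences exist, and fix a sign $\sigma\in\{1,-1\}$. Let $\Theta_\sigma$ be the supremum of $\limsup_k\sigma\Theta(\cF_k)$ over all degenerating sequences. We call such a sequence \emph{extremal} if $\sigma\Theta(\cF_k)\to\Theta_\sigma$. Extremal sequences exist by a diagonal argument. A \emph{descendant} of a sequence is obtained by passing to a subsequence and replacing each chart by an iterated subchart.

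\subsection{Descent along the neck}

\begin{lemma}\label{lem:inherit}
Let $\cF_k$ be extremal and $z+s\overline Q\subset Q$. Then the subcharts at $(z,s)$ form an extremal sequence.
\end{lemma}

\begin{proof}
The measures $|\Rm|^2dV$ converge to a measure $\nu$ on the axis. The curvature densities of the subcharts at any $(z,s)$ converge to $s^{-m}\int\phi((y-z)/s)\,d\nu$. The product of this number with $\sigma$ is at most $\Theta_\sigma$. Letting $s\to0$ gives $\sigma\nu\le\Theta_\sigma\,dy$ on $Q$. On the other hand, $\sigma\int\phi\,d\nu=\Theta_\sigma$, $\int\phi\,dy=1$ and $\{\phi>0\}=Q$. Hence $\sigma\nu=\Theta_\sigma\,dy$ on $Q$.
\end{proof}

Put $V_*=\omega_m^{-1}(R^2-1)^{-m/2}$. In the cone, $B_R(q)$ meets the axis in a ball of measure $1/V_*$. We call a degenerating sequence \emph{uniform} if it is concentrated, $F/E\to0$ and $\sV=V_*\,dy$.

\begin{proposition}\label{prop:uniform}
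Every extremal sequence has a descendant that is extremal and uniform.
\end{proposition}

\begin{proof}
\emph{Step 1: we may assume that $(\sV+\sF)(Q)>0$.} Choose $\Lambda_k\to\infty$ with $\Lambda_kE_k^\alpha\to0$. Let $k$ be large. For a decaying chart with $E\le\eps_1$, Lemma~\ref{lem:mean} gives
\[
 \sum p_z\big(\sigma\Theta(\cF_z)-\Lambda_kE(\cF_z)^\alpha\big)
 \ge\sigma\Theta-CE^{1/2}-\tfrac12\Lambda_kE^\alpha\ge\sigma\Theta-\Lambda_kE^\alpha .
\]
So we can pass to a subchart without decreasing $\sigma\Theta-\Lambda_kE^\alpha$. Start from $\cF_k$, and repeat this as long as the chart is decaying. Throughout the process, $\sigma\Theta-\Lambda_kE^\alpha\ge\Theta_\sigma-o(1)$. Since $\Theta$ is bounded, $E^\alpha\le C/\Lambda_k$ throughout.

The process stops, because $M_k$ is almost Euclidean at very small scales, whereas charts are close to $\cC$. The final charts form an extremal sequence and are not decaying. Lemma~\ref{lem:decay} gives the claim.

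\emph{Step 2: we may also assume that the sequence is concentrated.} By the differentiation theorem for measures, there are $z\in Q$ and $c>0$ with $(\sV+\sF)(B_s(z))\ge cs^m$ for small $s$. Then
\[
 I(s):=\sV(B_s(z))+s^2\sF(B_s(z))\ge cs^{m+2}.
\]
So there are arbitrarily small $s$ with $I(2Rs)\le(4R)^{m+3}I(s/2)$. For the subcharts at such a pair $(z,s)$, formulas \eqref{eq:Hchild}, \eqref{eq:child} and \eqref{eq:smooth} give
\begin{gather*}
 \limsup_kE'/E\le s^{-n}I(2Rs)+C,\\
 \liminf_kE^{-1}\int_{\{|u'|<1/2,\ \rho'<1/4\}}(|H'|^2+G')\,dV_{g'}\ge s^{-n}I(s/2)\ge c's^{-2}.
\end{gather*}
Over a compact set off the axis, the same normalized integral has upper limit at most $C$, by \eqref{eq:smooth}. Let $s\to0$ and take a diagonal sequence. It is concentrated and has $(\sV+\sF)(\overline B_{1/2})>0$. By Lemma~\ref{lem:inherit} it can be chosen extremal.

\emph{Step 3.} By Theorem~\ref{thm:balance}(b), we now have $\sV(Q)>0$. By Theorem~\ref{thm:balance}(a), $\sV=V\,dy$ for a function $V$. Choose a Lebesgue point $z\in Q$ with $V(z)>0$ and $\sF(B_s(z))=O(s^m)$. For the subcharts at $(z,s)$, first let $k\to\infty$ and then $s\to0$. By \eqref{eq:child},
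\[
 s^4E'/E\to V(z)/V_*,\qquad s^4F'/E\to0 .
\]
Their measures $\sV$ converge to $V_*\,dy$. A diagonal sequence is uniform, and it can be chosen extremal by Lemma~\ref{lem:inherit}.
\end{proof}

\subsection{Growth of the excess}
From now on a \emph{child} of a chart means a subchart at $(z,1/L)$ with $z\in Q_L$ and $w=0$.

\begin{lemma}\label{lem:growth}
Suppose that a sequence is concentrated, with $F/E\to0$ and $\sV\ne0$. Then $\sV=V_0\,dy$ for a constant $V_0>0$. Every sequence of its children is uniform and satisfies $E'/E\to L^4V_0/V_*$.
\end{lemma}

\begin{proof}
We have $\sF=0$, so Theorem~\ref{thm:balance}(a) gives the first statement. The others follow from \eqref{eq:Hchild} and \eqref{eq:child}.
\end{proof}

\begin{proposition}\label{prop:chain}
Let $\cF_k^0$ be extremal and uniform. There are $l_k\to\infty$ and charts $\cF_k^1,\dots,\cF_k^{l_k}$, each a child of the preceding one, such that:
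\begin{enumerate}[label=(\arabic*)]
\item $E_k^{l+1}\ge L^3E_k^l$ for $l<l_k$, and $c\le E_k^{l_k}\le\eps_1$ for some $c>0$;
\item $\max_lF_k^l/E_k^l\to0$;
\item $\sigma\Theta(\cF_k^l)\ge\Theta_\sigma-o(1)-C(E_k^l)^{1/2}$, uniformly in $l$.
\end{enumerate}
\end{proposition}

\begin{proof}
Call a chart \emph{growing} if $E\le\eps_1$, every child has $E'\ge L^3E$, and
\[
 \int\phi(u)\chi(\rho)|H|^2\,dV\ge\tfrac12V_*E .
\]
By Lemma~\ref{lem:growth}, the members of a uniform sequence are eventually growing. For a growing chart, Lemma~\ref{lem:mean} and $L\ge2C_1$ give
\[
 \sum p_z\frac{F(\cF_z)}{E(\cF_z)}\le\frac FE .
\]
Choose $\Lambda_k\to\infty$ with $\Lambda_kF_k^0/E_k^0\to0$. By averaging, a growing chart has a child on which $\sigma\Theta-\Lambda_kF/E$ has decreased by at most $CE^{1/2}$. Pass to such children as long as the chart is growing. The excess increases geometrically, so there is a last growing chart $\cF_k^{l_k}$. Its chosen child $\cF_k^{l_k+1}$ is not growing. Summing the errors, we get
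\[
 \sigma\Theta(\cF_k^l)-\Lambda_kF_k^l/E_k^l\ge\Theta_\sigma-o(1)-C(E_k^l)^{1/2}\qquad(l\le l_k).
\]
This proves (3). It also proves (2), since $\Theta$ is bounded.

Suppose that $E_k^{l_k}\to0$ along a subsequence. We claim that $\cF_k^{l_k}$ is concentrated. If $l_k$ is bounded, this follows from Lemma~\ref{lem:growth}. If $l_k\to\infty$, fix $j\ge1$ and apply \eqref{eq:smooth} to the degenerating sequence $\cF_k^{l_k-j}$. By \eqref{eq:Hchild}, on each compact set off the axis of $\cF_k^{l_k}$ we have, for large $k$,
\[
 |H_k^{l_k}|^2\le CE_k^{l_k-j}\le CL^{-3j}E_k^{l_k}.
\]
The constant $C$ does not depend on $j$. So $\bar H=0$, and the other two limits vanish by (2). This proves the claim.

The charts $\cF_k^{l_k}$ are growing, so $\sV\ne0$. By Lemma~\ref{lem:growth}, the sequence $\cF_k^{l_k+1}$ is uniform and hence eventually growing. This is a contradiction. Thus $E_k^{l_k}\ge c$. Since $E_k^0\to0$ and $E_k^{l+1}\le CE_k^l$, we also get $l_k\to\infty$.
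\end{proof}

\subsection{The limit at the bubble scale}

\begin{proposition}\label{prop:bubble}
The pointed manifolds of the charts $\cF_k^{l_k}$ subconverge to $\R^m\times Y$. Here $Y$ is a non-flat Ricci-flat K\"ahler ALE four-orbifold with group $\Gamma$ at infinity. For each orbifold point $p$, the points of $\R^m\times\{p\}$ are spinorial with group $\Gamma_p$, and $|\Gamma_p|<|\Gamma|$.
\end{proposition}

\begin{proof}
Let $(\hat M,\hat q)$ be the limit. For fixed $j\ge1$, the metric of $\cF_k^{l_k-j}$ is $t_{k,j}^{-2}$ times that of $\cF_k^{l_k}$, where $t_{k,j}\to t_j\in[(L/2)^j,(2L)^j]$. The domain of $\cF_k^{l_k}$ lies in the ball $B_{5n}$ of $\cF_k^{l_k-j}$.

By Proposition~\ref{prop:chain}(2), $F_k^{l_k-j}\to0$. So $\kappa\to0$, the spinors of these charts converge to parallel spinors, and the maps $u$ converge to maps with parallel orthonormal gradients. For different $j$, the spinors are linearly related and the maps are affinely related. Therefore they extend to all of $\hat M$. It follows that $\hat M=\R^m\times Y$. For each $j$, the limit of $t_ju$ is the projection to $\R^m$, up to a Euclidean motion.

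Since $E_k^{l_k-j}\le L^{-3j}\eps_1$, the balls $B_{10n}$ of the limit charts converge to a ball in $\cC$ as $j\to\infty$. In particular, $\hat M$ has Euclidean volume growth. Theorem~\ref{thm:known}, applied at all scales, shows that $\int_Y|\Rm|^2<\infty$. It also shows that $Y$ has finitely many singular points, each with a tangent cone $\R^4/\Gamma_p$. By the removable singularity theorem and the existence of coordinates at infinity \cite{BKN,Ti90}, $Y$ is an ALE orbifold. The tangent cone of $\hat M$ at infinity is then $\cC$. The parallel spinors make $Y$ K\"ahler and make the singular points spinorial.

By volume comparison, $|\Gamma_p|\le|\Gamma|$. If equality holds, or if $Y$ is flat, then $\hat M=\cC$. We rule this out. If $\hat M=\cC$, the functions $f$ of $\cF_k^{l_k-j}$ converge to a locally bounded solution of $\Delta f=n$, which is smooth on the cover. The components of $\nabla^2f-g$ are harmonic, and their squared $L^2$ norms are at most $CL^{-3j}$. So $|\nabla^2f-g|^2\le CL^{-3j}$ on the ball $B_{5n}$ of that chart. By Lemma~\ref{lem:approx}(1), the Hessians do not concentrate on the axis. Together with \eqref{eq:Hchild} and $F\to0$, this gives $\limsup E_k^{l_k}\le CL^{-3j}$ for every $j$. This contradicts $E_k^{l_k}\ge c$.
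\end{proof}

\section{Energy quantization}\label{sec:proofs}

We first reduce the computation of $\vartheta$ to the case of a cone.

\begin{lemma}\label{lem:reduce}
Suppose that Theorem~\ref{thm:cone} holds for all spinorial cones with $|\Gamma|\le N$. Then, in \eqref{eq:defect}, $\vartheta(x)=e(\Gamma_x)$ at $\cH^m$-almost every spinorial point with $|\Gamma_x|\le N$.
\end{lemma}

\begin{proof}
Let $\mu$ be the limit of the measures $|\Rm|^2dV$. By Theorem~\ref{thm:known}(2) and scaling, $\mu(B_t(x))\le Ct^m$ locally. This gives the decomposition \eqref{eq:defect}. The rectifiable set $\cS$ has density one almost everywhere \cite{Kir}. So the standard density theorems give
\[
 \lim_{t\to0}\frac{\mu(B_t(x))}{\omega_mt^m}=\vartheta(x)
\]
for $\cH^m$-almost every $x\in\cS$.

Let such a point $x$ be spinorial. By a diagonal argument, there are a subsequence, points $x_k\to x$ and scales $t_k\to0$ with the following properties. The manifolds $(M_k,t_k^{-2}g_k,x_k)$ converge to the spinorial tangent cone, and $t_k^{-m}\int_{B_{t_k}(x_k)}|\Rm|^2\to\omega_m\vartheta(x)$. By Theorem~\ref{thm:cone}, the last limit is $\omega_me(\Gamma_x)$.
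\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:cone}]
We use induction on $|\Gamma|$, and assume the theorem for all smaller groups. We claim that
\begin{equation}\label{eq:claim}
 \Theta(\cF_k)\to e(\Gamma)\quad\text{for every degenerating sequence of charts.}
\end{equation}
Fix $\sigma$, take an extremal sequence, and apply Propositions~\ref{prop:uniform}, \ref{prop:chain} and \ref{prop:bubble}. Write $\hat q=(0,y_0)\in\R^m\times Y$. By Lemma~\ref{lem:reduce} and the induction hypothesis, the curvature measures of the charts $\cF_k^{l_k}$ converge to $\cH^m\otimes\mu_Y$, where
\[
 \mu_Y=|\Rm_Y|^2\,dV+\sum_pe(\Gamma_p)\delta_p .
\]
When $|\Gamma|=2$ the sum is empty, which starts the induction. By Lemma~\ref{lem:ALE}, $\mu_Y(Y)=e(\Gamma)$.

Fix a large $j$. In the chart $\cF_k^{l_k-j}$, Lemma~\ref{lem:pointwise} gives
\[
 \Theta(\cF_k^{l_k-j})=\int_{B_{9n}}\phi(u)|\Rm|^2\,dV+O(L^{-3j}).
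\]
In the limit, this ball contains $\{u\in Q\}\times B_{t_j}(y_0)$, and $t_ju$ is an isometric coordinate on $\R^m$. So every limit point of the integral lies between $\mu_Y(B_{t_j}(y_0))$ and $\mu_Y(Y)$. On the other hand, Proposition~\ref{prop:chain} gives
\[
 \liminf_k\sigma\Theta(\cF_k^{l_k-j})\ge\Theta_\sigma-CL^{-3j/2}.
\]
Letting $j\to\infty$, we get $\Theta_\sigma\le\sigma e(\Gamma)$. As this holds for both signs, \eqref{eq:claim} follows.

Now let $M_k\to\cC$, and let $\nu$ be any limit of the curvature measures. It is carried by the axis. Fix $z\in\R^m$ and $s>0$, recentre at $z$, and rescale by $s^{-1}$. By Lemma~\ref{lem:approx}(2), we can approximate on $B_{2R}$ the functions $y_i$ and $\frac12(|y|^2+r^2)$, and a basis of parallel spinors. After normalization, Lemma~\ref{lem:approx}(1) shows that these data form a degenerating sequence of charts. So \eqref{eq:claim} gives
\[
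 s^{-m}\int\phi\Big(\frac{y-z}s\Big)\,d\nu=e(\Gamma).
\]
Since $z$ and $s$ are arbitrary, $\nu=e(\Gamma)\,dy$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Part (1) follows from Theorem~\ref{thm:cone} and Lemma~\ref{lem:reduce}.

For (2), rescale a subsequence about points $x_k\to x$, at scales tending to zero, so that it converges to the spinorial tangent cone. As above, it carries a degenerating sequence of charts. By \eqref{eq:claim} this sequence is extremal. Section~\ref{sec:bubble} therefore gives a K\"ahler bubble $Y_1$ at $x$ with group $\Gamma_x$ at infinity. Repeat the construction at $(0,p)$ for each orbifold point $p\in Y_1$, and continue. The orders of the groups decrease strictly, so the tree is finite. Now sum the identities of Lemma~\ref{lem:ALE} over the tree. The contribution of each orbifold point cancels that of the end of the next bubble, and both formulas follow.
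\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
By Theorem~\ref{thm:known}(3), it suffices to find a parallel spinor on a tangent cone of the form $\R^m\times\R^4/\Gamma$.

In case (a), the canonical spin$^c$ structure has a parallel spinor. In case (b), the given spinor has constant length, and its Killing constant is bounded in terms of $K$. In both cases there are spinors with $|\psi_k|=1$ and $|\nabla\psi_k|\le C$. They give a parallel unit spinor on every tangent cone.

In case (c), the volume density is $1/|\Gamma|$, so $\Gamma$ has order $2$ or $3$ almost everywhere. The limit spin structure lifts a generator to an element $(\gamma_+,\gamma_-)\in SU(2)\times SU(2)$ of the same order. Since the action on $S^3$ is free, $\gamma_+$ and $\gamma_-$ are not conjugate. The group $SU(2)$ has only one conjugacy class of elements of order $2$, and only one of order $3$. So one of $\gamma_\pm$ is the identity, and the cone has a parallel spinor.
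\end{proof}

\end{document}
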